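\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,mathtools,enumitem}
\usepackage[a4paper,margin=2.3cm]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{claim}[theo]{Claim}
\newtheorem{corl}[theo]{Corollary}
\numberwithin{equation}{section}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\B}{\mathcal B}
\newcommand{\M}{\mathcal M}
\newcommand{\eps}{\varepsilon}
\newcommand{\ee}{\mathrm e}
\newcommand{\one}{\mathbf 1}

\title{Coloring linear hypergraphs beyond the shattering threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study colorings and random independent sets of linear $k$-uniform hypergraphs when $k$ is large. Our first result is that every such hypergraph of maximum degree at most
\[
\bigl(\sqrt{3/2}-o(1)\bigr)\,2^{k-1}\log k
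\]
is $2$-colorable. This improves the bound of Kozik and Shabanov, for a problem of Erd\H os and Lov\'asz, by a factor of order $\log k$. It also passes the shattering threshold $2^{k-1}\log k$ of random hypergraphs, which was proposed as the barrier for efficient algorithms. The proof is constructive, and it $2$-colors random hypergraphs in polynomial time at densities a constant factor above that threshold. The same holds for any fixed number $q$ of colors. Our second result gives a random independent set containing each vertex with probability at least $1/q$ whenever the maximum degree is at most $(c_*-o(1))q^{k-1}\log k$, where $c_*=3.10\ldots$

Both results come from an ordered random process in which each vertex is picked with probability proportional to a likelihood ratio, and in which the colors play different roles.
\end{abstract}

\maketitle

\section{Introduction}

How large can the degrees of a hypergraph without short cycles be before it stops being $q$-colorable? A hypergraph is \emph{$k$-uniform} if all its edges have $k$ vertices, and \emph{linear} if no two edges share two vertices. An \emph{independent set} contains no edge, and a \emph{$q$-coloring} is a partition into $q$ independent sets. We write $\Delta=\Delta(G)$ for the maximum degree. The fractional chromatic number $\chi_f(G)$ is at most $q$ if some random independent set contains every vertex with probability at least $1/q$.

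The question has been studied in two regimes. In the first, $k$ is fixed and $q\to\infty$. For triangle-free graphs, the condition $\Delta\le(1-o(1))q\log q$ gives an independent set of density $1/q$ by Shearer's theorem~\cite{Sh}, and a $q$-coloring by Molloy's~\cite{Mo}. For linear hypergraphs with $k\ge3$, results of the corresponding order $q^{k-1}\log q$ are due to Duke, Lefmann and R\"odl~\cite{DLR} and to Frieze and Mubayi~\cite{FM}. For hypergraphs of girth at least five, Dhawan, Methuku and Vo~\cite{DMV} recently reached
\begin{equation}\label{eq:fixedk}
\Delta\le(1-o(1))\,q^{k-1}\log q ;
\end{equation}
see also~\cite{YZ1,DLMVY}. Yu and Zhang~\cite{YZ} extended the ordered process of Martinsson and Steiner~\cite{MS} to hypergraphs. They proved that \eqref{eq:fixedk}, even with degeneracy in place of $\Delta$, implies $\chi_f\le q$ for linear hypergraphs with no Berge $4$-cycle.

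In the second regime, $q$ is fixed and $k\to\infty$. Erd\H os and Lov\'asz~\cite{EL} introduced the local lemma to show that $\Delta\le q^{k-1}/(4k)$ suffices for every $k$-uniform hypergraph, and they began the study of the linear case. After work of Szab\'o~\cite{Sz}, Kostochka and Kumbhat~\cite{KK} and others, Kozik and Shabanov~\cite{KS} proved that $\Delta\le c\,q^{k-1}$ suffices for linear hypergraphs, with an absolute constant $c>0$. To our knowledge this is the best previous bound. In the other direction, Kostochka and R\"odl~\cite{KR} constructed hypergraphs of arbitrarily large girth with $\Delta\le\lceil kq^{k-1}\log q\rceil$ and no $q$-coloring.

Random hypergraphs suggest a common limit for both lines of work, the \emph{shattering threshold}
\begin{equation}\label{eq:shatter}
(1+o(1))\,q^{k-1}\log(kq).
\end{equation}
Heuristically, a given color is available at a given vertex with probability $\exp(-\Delta/q^{k-1})$, and there are about $kq$ ways to recolor one vertex of an edge. Above \eqref{eq:shatter}, typically none of them is available; see~\cite{GDSZ}. For $q=2$, Achlioptas and Coja-Oghlan~\cite{ACO} proved that the set of colorings of a random hypergraph breaks into exponentially many well-separated clusters once the average degree exceeds $(1+o(1))2^{k-1}\log k$. They proved the same for graph coloring and $k$-SAT, and proposed shattering as the barrier to efficient algorithms. For random $k$-SAT, an algorithm of Coja-Oghlan~\cite{CO} reaches the threshold. For hypergraph $2$-coloring, the biased measures studied in statistical physics move it only in lower-order terms~\cite{BS}.

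We show that in the second regime the threshold \eqref{eq:shatter} can be passed by a constant factor. This holds for every linear hypergraph, and the coloring can be found efficiently.

\subsection{Main results}

All logarithms are natural. Put $\psi(u):=1+(u-1)\ee^u$ and
\[
c_*:=\exp\left(\int_0^1\frac{u(\ee^u-1)}{\psi(u)}\,du-\int_1^\infty\frac{u}{\psi(u)}\,du\right),
\qquad
c_q:=\max\left\{2\Bigl(\frac38\Bigr)^{1/q},\ \frac{((q-1)c_*)^{1-1/q}}{q}\right\}.
\]
Numerical integration gives $c_*=3.10\ldots$. We have $c_q\ge\sqrt{3/2}>1.22$ for every $q\ge2$, and $c_q\to c_*$ as $q\to\infty$.

\begin{theo}\label{thm:color}
Fix an integer $q\ge2$ and $\eps>0$, and let $k$ be sufficiently large. Every linear $k$-uniform hypergraph $G$ with
\[
\Delta(G)\le(1-\eps)\,c_q\,q^{k-1}\log k
\]
is $q$-colorable. For fixed $k$, a randomized algorithm finds a coloring in expected polynomial time.
\end{theo}

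\begin{theo}\label{thm:frac}
Fix a real number $q>1$ and $\eps>0$, and let $k$ be sufficiently large. Every linear $k$-uniform hypergraph $G$ with
\[
\Delta(G)\le(1-\eps)\,c_*\,q^{k-1}\log k
\]
satisfies $\chi_f(G)\le q$.
\end{theo}

Both theorems are cases of one statement. Let $\varphi(\lambda):=\lambda\log\lambda-\lambda+1$. For $\kappa>0$, call a pair $(A,\alpha)\in(0,\infty)\times[0,1]$ \emph{$\kappa$-admissible} if there is a continuous nonincreasing function $\lambda\colon(0,\infty)\to[1,\infty)$, unbounded near $0$ and with $\int_1^\infty(\lambda-1)<\infty$, such that for all $\tau>0$,
\begin{equation}\label{eq:adm}
b(\tau)\,\varphi(\lambda(\tau))+\alpha\ee^{-\kappa\tau}\le1,
\qquad\text{where}\quad
b(\tau):=A\exp\Bigl(\tau-\int_\tau^\infty(\lambda-1)\Bigr).
\end{equation}

\begin{theo}\label{thm:main}
Fix an integer $m\ge1$, reals $\kappa,C>0$ and $\eps\in(0,1)$, and a $\kappa$-admissible pair $(A,\alpha)$. Let $k$ be sufficiently large, and let $x,y>0$ satisfy $mx+y=1$ and $|mx/y-\kappa|\le C/k$. Let $G'\subseteq G$ be linear $k$-uniform hypergraphs on a set $V$ with
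\[
\Delta(G)\,x^{k-1}\le(1-\eps)A\log k,
\qquad
\Delta(G')\,y^{k-1}\le(1-\eps)\alpha\log k,
\]
and let $\M$ be a family of pairwise disjoint $(k-1)$-subsets of $V$. Then there is a random partition $V=I_0\cup I_1\cup\dots\cup I_m$ such that
\begin{enumerate}[label=\textnormal{(\arabic*)}]
\item $I_1,\dots,I_m$ are independent in $G$, $I_0$ is independent in $G'$, and no part contains a member of $\M$;
\item $\P(v\in I_i)\ge x$ for all $v\in V$ and $1\le i\le m$.
\end{enumerate}
For fixed $k$, the partition can be sampled in expected polynomial time.
\end{theo}

The constants $c_q$ have not been optimized. Our results do not improve \eqref{eq:fixedk} when $k$ is fixed and $q\to\infty$, and they leave a factor of order $k/\log k$ between Theorem~\ref{thm:color} and the construction in~\cite{KR}.

\subsection{Applications}

Let $H_k(n,d)$ be a uniformly random $k$-uniform hypergraph with $n$ vertices and $\lfloor dn/k\rfloor$ edges.

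\begin{corl}\label{cor:random}
Fix $q\ge2$ and $\eps>0$, let $k$ be a sufficiently large constant, and fix $d\le(1-\eps)c_q\,q^{k-1}\log k$. There is a randomized polynomial-time algorithm that finds a $q$-coloring of $H_k(n,d)$ with probability tending to $1$ as $n\to\infty$.
\end{corl}

For $q=2$ this covers $d=1.22\cdot2^{k-1}\log k$, where the set of colorings is shattered by~\cite{ACO}. So for random hypergraph $2$-coloring, the algorithmic threshold and the shattering threshold differ in the leading term.

The second application concerns the least number of edges in a linear hypergraph that is not $q$-colorable, a quantity also introduced in~\cite{EL}.

\begin{corl}\label{cor:edges}
For fixed $q\ge2$ and $k\to\infty$, every linear $k$-uniform hypergraph that is not $q$-colorable has at least $(c_q^2/2-o(1))\,q^{2k-4}\log^2k$ edges.
\end{corl}

This improves the bound $\Omega(q^{2k-4})$ of~\cite{KS} by a factor of order $\log^2k$.

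\subsection{Proof overview}

Take $q=2$. We start from a random coloring in which red is slightly more frequent than blue. No edge is then entirely blue, but many are entirely red. We turn red vertices blue, a fraction $1/k$ of them per unit of time. Suppose that $\tau$ units of time remain. A red vertex lies in about $b(\tau)\log k$ entirely red edges, and turning it blue would complete about $\alpha\ee^{-\tau}\log k$ blue edges. The two counts are close to independent Poisson variables.

Since we need only about one vertex in $k$, we can insist on any event of probability $k^{-1+\eps}$. We insist that the vertex completes no blue edge and lies in $\lambda(\tau)$ times the expected number of red edges. Inequality \eqref{eq:adm} says that this event is likely enough. Red edges now disappear $\lambda(\tau)$ times faster than under uniform choices, and almost none is left at time $\tau=0$. The final densities $x,y$ are both $1/2+O(1/k)$, with $\Delta x^{k-1}=A\log k$ and $\Delta y^{k-1}=\alpha\log k$. Hence $\Delta\approx\sqrt{A\alpha}\,2^{k-1}\log k$, and the pair $(A,\alpha)=(2,3/4)$ is admissible. The argument uses the fact that turning a vertex blue can only create blue edges, so it does not apply to $k$-SAT.

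We implement the choice by picking each vertex with probability proportional to a likelihood ratio of mean one. Such compensating weights are the basis of the ordered processes in~\cite{MS,YZ}, where they offset the chance of being blocked. Here they also favor vertices of large degree, as in the greedy covering algorithm~\cite{Lo}.

There are two further steps. First, only a small random set of vertices may change color, and this removes all short cycles from the relevant edges, as sampling does in~\cite{DLR}. Second, a reserved set of vertices repairs the few remaining edges. Both steps use the local lemma with partial resampling~\cite{HS}.

\subsection{Organization}
Section~\ref{sec:prelim} contains the resampling lemma and two calculations. Section~\ref{sec:main} proves Theorem~\ref{thm:main}, and Section~\ref{sec:deduce} deduces Theorems~\ref{thm:color} and~\ref{thm:frac}. The corollaries are proved in Section~\ref{sec:cor}.

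\section{The resampling process and auxiliary lemmas}\label{sec:prelim}

Let $\xi=(\xi_v)$ be a finite family of independent random variables. A \emph{test} is a nonnegative function $Y$ of the variables in a specified set, its \emph{support}. We consider a finite family of tests, partitioned into \emph{groups}. The \emph{load} of a variable is the sum of $\E Y$ over the tests whose support contains it. The load of a group is the sum of $\E Y$ over its tests. To \emph{forbid} an event means to add its indicator as a test in a group of its own.

The next lemma is a form of the partial resampling theorem of Harris and Srinivasan~\cite{HS}, together with the distributional bound of~\cite{HSS}. We include the proof, which follows Moser and Tardos~\cite{MT}.

\begin{lemma}\label{lem:lll}
Suppose that every support has fewer than $s$ elements and every load is at most $\omega\le1/(3s)$. Then there is a random assignment $\xi'$ such that in each group the values $Y(\xi')$ sum to less than $1$. For every event $\mathcal E$ determined by $j$ variables,
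\[
\P(\xi'\in\mathcal E)\le(1+2\omega)^j\,\P(\xi\in\mathcal E).
\]
The assignment is produced by a process that resamples each variable at most $2\omega$ times in expectation.
\end{lemma}

\begin{proof}
For each variable prepare an infinite list of independent samples, and start with the first entries. While some group has sum at least $1$, take the first such group and select one of its tests with probability proportional to its current value. Then advance the lists of the variables in its support. A test of current value $Y$ is selected with probability at most $\min\{1,Y\}$.

The \emph{slots} of a test are its group and the variables in its support. The witness tree of a step has that step as its root. It is built by reading the earlier steps backwards and attaching each to a deepest node with which it shares a slot, if there is one. Different steps have different trees, and two children of one node share no slot.

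A tree determines, for each node, the list entries that were current on its support. These sets of entries are disjoint for different nodes. The tree also determines the number $i$ such that the node is the $i$th selection from its group. Condition on the lists. Given the past, the probability that this $i$th selection is the required test, with the required entries current, is at most $\min\{1,Y\}$ evaluated at those entries. Different nodes refer to different selections, so these bounds multiply. Averaging over the lists, a given tree occurs with probability at most the product of $\E Y$ over its nodes.

Let $Z_d$ be the maximum, over slots, of the total of these products over trees of height at most $d$ whose root uses that slot. Then $Z_0\le\omega$ and $Z_{d+1}\le\omega(1+Z_d)^s$. Since $(1+2\omega)^s\le\ee^{2/3}<2$, induction gives $Z_d\le2\omega$. Thus each slot is used at most $2\omega$ times in expectation, and the process stops. For the bound on $\mathcal E$, append a last step that reads the $j$ variables, and apply the same count to its witness tree.
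\end{proof}

The following inequality bounds a moment of the likelihood ratio.

\begin{lemma}\label{lem:moment}
For $\lambda\ge1$, $\pi\in[0,1]$ and $\zeta>0$,
\[
\frac{1+(\lambda^{1+\zeta}-1)\pi}{(1+(\lambda-1)\pi)^{1+\zeta}}
\le\exp\bigl(\zeta(1+\zeta)\lambda^\zeta\varphi(\lambda)\,\pi\bigr).
\]
\end{lemma}

\begin{proof}
Put $a=\lambda^{1+\zeta}-1$ and $c=\lambda-1$, so that $a\ge(1+\zeta)c$. The logarithm of the left side vanishes at $\pi=0$. Its derivative in $\pi$ is
\[
\frac a{1+a\pi}-\frac{(1+\zeta)c}{1+c\pi}\le a-(1+\zeta)c
=\zeta(1+\zeta)\int_1^\lambda(\lambda-u)u^{\zeta-1}\,du
\le\zeta(1+\zeta)\lambda^\zeta\varphi(\lambda).\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:adm}
The pair $(2,3/4)$ is $\kappa$-admissible for every $\kappa\ge1$. The pair $((1-\alpha)c_*,\alpha)$ is $\kappa$-admissible for all $\kappa>0$ and $\alpha\in[0,1)$.
\end{lemma}

\begin{proof}
For the first pair, put $z=\ee^{-\tau/2}$ and $\lambda=1/(1-z)$. Then $b=2(1-z)^2/z^2$, and
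\[
b\,\varphi(\lambda)=\frac{2(1-z)(-\log(1-z)-z)}{z^2}=1-z^2g(z),
\qquad
g(z):=\sum_{n\ge1}\frac{2z^{n-2}}{(n+1)(n+2)}.
\]
Since $\ee^{-\kappa\tau}\le z^2$, it suffices to show that $g\ge3/4$ on $(0,1)$. The function $g$ is convex, and the closed form gives
\[
g(0.7)=0.7814\ldots,\qquad g(0.75)=0.7722\ldots,\qquad g(0.8)=0.7720\ldots.
\]
On $[0.75,0.8]$ it lies above the line through the first two of these points. Elsewhere it lies above the line through the last two. In both cases $g>0.76$.

For the second pair, define $\lambda$ by $\lambda(\tau)=\ee^u$, where $\tau=\int_u^\infty t/\psi(t)\,dt$ and $u\in(0,\infty)$. As $\psi(t)\sim t^2/2$ near $0$, the map $u\mapsto\tau$ is a decreasing bijection of $(0,\infty)$. We have $\varphi(\lambda)=\psi(u)$ and $\psi'(u)=u\ee^u$. Hence $-\log\psi(u)-\tau$ has derivative $\lambda-1$ with respect to $\tau$. Since $\psi(1)=1$, its limit as $\tau\to\infty$ is $\log c_*$. Therefore $A=(1-\alpha)c_*$ gives $b=(1-\alpha)/\psi(u)$ and $b\,\varphi(\lambda)=1-\alpha$.
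\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}

Asymptotic notation refers to $k\to\infty$, and is uniform over hypergraphs, vertices and rounds. Put
\[
\ell=\log k,\quad \delta=\eps/4,\quad \theta=k^{\delta-1},\quad h=\ell^{-10},\quad T=\ell^2,\quad L=\ell^5,\quad R=\lceil(T+1/\ell)/h\rceil.
\]
The process has $R$ rounds, followed by a repair round $R+1$. Round $r$ starts at time $\tau_r:=T-(r-1)h$. Let $\lambda$ and $b$ be as in \eqref{eq:adm}, and choose $\tau_*$ with $\lambda(\tau_*)=L$; then $\tau_*=o(1)$. Put $\hat\tau_r=\max\{\tau_r,\tau_*\}=\tau_r+o(1)$. Define $\lambda_r=1$ if $\tau_r>T/2$, and $\lambda_r=\lambda(\hat\tau_r)$ otherwise.

The sum $S_r:=h\sum_{i<r}\lambda_i$ is a Riemann sum of a monotone function bounded by $L$, so it differs from the corresponding integral by at most $hL=o(1)$. Also $\int_{T/2}^\infty(\lambda-1)=o(1)$. Hence
\begin{equation}\label{eq:riemann}
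A\,\ee^{T-S_r}\le(1+o(1))\,b(\hat\tau_r),
\qquad
\ell^4-o(1)\le S_{R+1}\le2\ell^7.
\end{equation}
The lower bound on $S_{R+1}$ comes from the rounds with $\tau_r\le0$.

\subsection{The initial labeling}

Put $x_0=x(1+(R+2)h/k)$, $y_0=1-mx_0$ and $p=h/(k\theta)$. Label the vertices independently as follows. A vertex receives each color $i\in\{1,\dots,m\}$ with probability $x_0$, and color $0$ with probability $y_0$. A vertex of nonzero color is then placed in $V_r$ with probability $p$ for each $r\le R+1$, and otherwise in none of these disjoint sets. Note that $(R+1)p=O(\ell^2k^{-\delta})$.

The vertices of $V_1\cup\dots\cup V_{R+1}$ are \emph{active}, and those of $V_{R+1}$ are \emph{final}. The only change we shall make is to give some active vertices the color $0$. So only two kinds of edges matter. An edge of $G$ is \emph{red} if all its vertices have the same nonzero color. An edge $f$ of $G'$ is \emph{blue} if each of its vertices is active or has color $0$; its \emph{kernel} $K(f)$ is its set of active vertices.

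For $v\in V_r$, consider the blue edges $f\ni v$ with $K(f)\subseteq V_1\cup\dots\cup V_r$. Let $\B^<(v)$ consist of those with $K(f)\cap V_r=\{v\}$, and let $\B^=(v)$ consist of the others.

\begin{claim}\label{clm:label}
There is a random labeling that always has the following properties.
\begin{enumerate}[label=\textnormal{(\roman*)}]
\item\label{L1} The red and blue edges form no Berge cycle of length at most $\ell^{13}$.
\item\label{L2} Every red edge has an inactive vertex, and has at least $(1-\ell^{-8})h/\theta$ vertices in each $V_r$. Every kernel has at least two vertices. Every member of $\M$ has two inactive vertices of different colors.
\item\label{L3} Every vertex lies in at most $(1-\eps+o(1))A\ell\,\ee^T$ red edges.
\item\label{L4} For every $r\le R+1$ and $v\in V_r$,
\begin{gather*}
\sum_{f\in\B^<(v)}\theta^{|K(f)|-1}\le(1-\eps+o(1))\alpha\ell\,\ee^{-\kappa\tau_r}+1,\\
\sum_{f\in\B^=(v)}\theta^{|K(f)|-1}\le\ell^{-8},
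\qquad
\sum_{f:\,v\in K(f)}(3\theta)^{|K(f)|-1}\le\ee^{O(\ell^2)}.
\end{gather*}
\end{enumerate}
Every event concerning the label of one vertex has at most $1+k^{-3}$ times its probability under the independent labeling.
\end{claim}

\begin{proof}
We apply Lemma~\ref{lem:lll} with $s=k^2$ and $\omega=\ee^{-\Omega(\ell^2)}$. Write $\Delta=\Delta(G)$ and $\Delta'=\Delta(G')$. For $0\le j\le R+1$ put $y_j=y_0+mx_0jp\theta$. Since $p\theta=h/k$ and $mx/y=\kappa+O(1/k)$,
\begin{equation}\label{eq:means}
\Delta x_0^{k-1}\le(1-\eps+o(1))A\ell\,\ee^T,
\qquad
\Delta'y_j^{k-1}\le(1-\eps+o(1))\alpha\ell\,\ee^{-\kappa(T-jh)}.
\end{equation}

For \ref{L1}, let $g=\lfloor\ell^{13}\rfloor$. For every Berge cycle of length at most $g$, forbid the event that each of its edges is red or blue. By linearity, each edge $e$ of such a cycle has $k-g$ vertices in no other edge of the cycle. So the event has probability at most the product over the cycle of
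\[
\rho_e:=m\,x_0^{k-g}+\one_{\{e\in G'\}}\bigl(y_0+(R+1)p\bigr)^{k-g}.
\]
We have $\rho_e\le\ee^{-\Omega(k)}$, and $\sum_{e\ni v}\rho_e\le\exp(O(\ell^2k^{1-\delta}))$ for every $v$. List the edges of a cycle in order, starting with one that contains a given vertex. The last edge meets two earlier edges in distinct vertices, so there are at most $k^2$ choices for it. The resulting load is at most
\[
g\,\bigl(k\exp(O(\ell^2k^{1-\delta}))\bigr)^{g}\,k^2\ee^{-\Omega(k)}=\ee^{-\Omega(k)}.
\]

For \ref{L2}, forbid each violation. Given that an edge is red, its number of vertices in $V_r$ is binomial with mean $h/\theta=hk^{1-\delta}$. By Chernoff's inequality and \eqref{eq:means}, red edges contribute a load of at most $\exp(O(\ell^2)-\sqrt k)$. Kernels of size at most one contribute at most $\Delta'ky_0^{k-1}=\ee^{-\Omega(\ell^2)}$, and $\M$ contributes $\ee^{-\Omega(k)}$.

Each bound in \ref{L3} and \ref{L4} concerns a sum $\sum_{f\ni v}X_{v,f}$, taken over the edges of $G$ or of $G'$, where $X_{v,f}\in[0,a]$ depends only on the labels of $f\setminus\{v\}$. Let $\mu$ be the mean of one term multiplied by the relevant maximum degree. There are $O(R)$ types of sum, as follows. In the last three cases $X_{v,f}=0$ unless every vertex of $f\setminus\{v\}$ is active or has color $0$, and $n$ denotes the number of active ones.
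\begin{itemize}
\item For $1\le i\le m$, let $X_{v,f}$ indicate that all of $f\setminus\{v\}$ has color $i$. Here $a=1$ and $\mu=\Delta x_0^{k-1}$.
\item For $r\le R+1$, let $X_{v,f}=\theta^n$ if $n\ge1$ and all $n$ rounds are less than $r$, and $0$ otherwise. Here $a=\theta$ and $\mu\le\Delta'y_{r-1}^{k-1}$.
\item For $r\le R+1$, let $X_{v,f}=\theta^n$ if the largest of the $n$ rounds is $r$, and $0$ otherwise. Here $a=\theta$ and $\mu=\Delta'(y_r^{k-1}-y_{r-1}^{k-1})=O(\ell h)$.
\item Let $X_{v,f}=(3\theta)^n$. Here $a=1$ and $\mu\le\ee^{O(\ell^2)}$.
\end{itemize}
Let $t=\lceil\ell^3\rceil$. By \eqref{eq:means}, it suffices to make each sum less than $(1+1/\ell)\mu+ta$, and we may assume $\mu>0$. We use symmetric polynomials as in~\cite{SSS}. For each $v$ and each type, form a group with one test
\[
Y_F=\frac{t!}{((1+1/\ell)\mu)^t}\prod_{f\in F}X_{v,f}
\]
for each set $F$ of $t$ edges through $v$. If the sum is at least $(1+1/\ell)\mu+ta$, then choosing the edges of $F$ one at a time shows that $\sum_FY_F\ge1$. By linearity, the terms $X_{v,f}$ with a fixed $v$ are independent. So the group has load at most $(1+1/\ell)^{-t}$. A vertex $z$ lies in the support of $Y_F$ only if $z\in f\setminus\{v\}$ for some $f\in F$. Summing over such pairs $(v,f)$, each type contributes at most $kt(1+1/\ell)^{-t}=\ee^{-\Omega(\ell^2)}$ to the load of $z$.
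\end{proof}

We now fix a labeling as in Claim~\ref{clm:label}. By \ref{L2}, no edge is both red and blue.

\subsection{The ordered process}

For a blue edge $f$, let $j(f)$ be the number of its final vertices. Call $f$ \emph{guarded} if $|K(f)|\le\ell^4$ and $j(f)\le1$. The process looks only at red edges and guarded edges. Give each $v\in V_1\cup\dots\cup V_R$ an independent uniform \emph{coin} $\xi_v\in(0,1]$.

\medskip
\noindent\textbf{Ordered process.} For $r=1,\dots,R$, perform the following steps.
\begin{enumerate}
\item Call a red edge \emph{open at round $r$} if it contains no vertex confirmed in an earlier round. Let $\pi_r(e)$ be the probability that $e$ is open at round $r$.
\item Call $v\in V_r$ \emph{safe} if there is no guarded $f\in\B^<(v)$ with all of $K(f)\setminus\{v\}$ picked.
\item \emph{Pick} each $v\in V_r$ with $\xi_v\le\theta W_v$, where
\[
W_v:=\frac{\one_{\{v\text{ is safe}\}}}{\P(v\text{ is safe})}
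\prod_{\text{red }e\ni v}\frac{1+(\lambda_r-1)\one_{\{e\text{ is open at round }r\}}}{1+(\lambda_r-1)\pi_r(e)}.
\]
\item \emph{Confirm} each picked $v\in V_r$ for which there is no guarded $f\in\B^=(v)$ with all of $K(f)\setminus\{v\}$ picked.
\end{enumerate}
We use the definitions in the first two steps also for $r=R+1$.
\medskip

The probabilities in the definition of $W_v$ are not conditioned on earlier rounds, so they are determined by the labeling. The induction in Claim~\ref{clm:process} shows that $\P(v\text{ is safe})>0$.

To decide whether a vertex $u$ is safe, picked or confirmed, one reads the status of other vertices in edges through $u$, and so on recursively. Every coin that is read is reached from $u$ by a \emph{dependency walk} in the incidence graph of the red and guarded edges. All vertices on such a walk are active, and none after the first is final. The round never increases along the walk, and it can stay the same only at a step through an edge of some $\B^=(\cdot)$. After such a step only a pick is queried, so the next step lowers the round. Thus a dependency walk uses at most $2R+2$ edges.

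If a closed walk in a graph uses some incidence exactly once, then it contains a cycle. Since $R=O(\ell^{12})$, property \ref{L1} gives the following.
\begin{quote}
$(*)$ In the incidence graph of the red and blue edges, no closed walk of length $O(R)$ uses an incidence exactly once.
\end{quote}
We use this to show that certain events read disjoint sets of coins.

\begin{claim}\label{clm:indep}
Each of the following families is mutually independent.
\begin{enumerate}[label=\textnormal{(\alph*)}]
\item For $v\in V_r$: the coin of $v$ if $r\le R$; the events that $e$ is open at round $r$, for red $e\ni v$; and the events that all of $K(f)\setminus\{v\}$ is picked, for guarded $f\in\B^<(v)\cup\B^=(v)$.
\item For a guarded $f\in\B^<(v)\cup\B^=(v)$: the picks of the vertices of $K(f)\setminus\{v\}$. For an unguarded blue edge $f$: the picks of the vertices of $K(f)\setminus V_{R+1}$.
\item For a red edge $e$ and $r\le R$: the event that $e$ is open at round $r$, and the events $C_v$ for $v\in e\cap V_r$. Here $C_v$ says that $v$ would be confirmed if $e$ were declared open at round $r$.
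\item For a red edge $e$: the events that $v$ is safe, for $v\in e\cap V_{R+1}$.
\end{enumerate}
\end{claim}

\begin{proof}
In (a), the dependency walks that start in these edges never visit $v$. If two of the events read a common coin, their walks close up through $v$, and each of the two incidences at $v$ is used once. This contradicts $(*)$.

In (b), the walks never use $f$. Indeed, an unguarded edge is never read. A guarded edge is read only for the safety of its unique last vertex, or for confirmations in its last round. A common coin would give a closed walk that passes through $f$ once.

In (c) and (d), the walks for $v$ leave $v$ through edges other than $e$ and never return to $v$. The walks for the other events do not visit $v$; for a first step within round $r$, this follows from linearity. A common coin would give a closed walk using the incidence $(v,e)$ once.
\end{proof}

\begin{claim}\label{clm:process}
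Every vertex is picked with probability at most $\theta$. For every $r\le R+1$, every $v\in V_r$ and every red edge $e$,
\begin{align}
-\log\P(v\text{ is safe})&\le(1-\eps)\alpha\ell\,\ee^{-\kappa\hat\tau_r}+o(\ell),\label{eq:safe}\\
\pi_r(e)&\le\exp\bigl(-(1-3\ell^{-8})S_r\bigr)=(1+o(1))\,\ee^{-S_r}.\label{eq:open}
\end{align}
\end{claim}

\begin{proof}
The equality in \eqref{eq:open} follows from \eqref{eq:riemann}. We use induction on $r$. Suppose that \eqref{eq:open} holds for $r$, which is trivial for $r=1$, and that vertices of earlier rounds are picked with probability at most $\theta$.

Let $v\in V_r$. By Claim~\ref{clm:indep}(a) and (b),
\[
\P(v\text{ is safe})\ge\prod_{f\in\B^<(v)}\bigl(1-\theta^{|K(f)|-1}\bigr).
\]
All kernels have at least two vertices, so \ref{L4} gives \eqref{eq:safe}. Now let $r\le R$. The factors of $W_v$ are independent and have mean one. Hence $v$ is picked with probability $\E\min\{1,\theta W_v\}\le\theta$.

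It remains to prove \eqref{eq:open} for $r+1$. By \ref{L3}, \eqref{eq:riemann} and \eqref{eq:open},
\[
\mu_v:=\sum_{\text{red }e\ni v}\pi_r(e)\le(1-\eps+o(1))\,\ell\,b(\hat\tau_r).
\]
Either $\lambda_r=\lambda(\hat\tau_r)$ or $\varphi(\lambda_r)=0$. So \eqref{eq:adm} and \eqref{eq:safe} give
\begin{equation}\label{eq:budget}
\mu_v\varphi(\lambda_r)-\log\P(v\text{ is safe})\le(1-\eps+o(1))\,\ell.
\end{equation}

Fix a red edge $e\ni v$. If $e$ is declared open, then $W_v=cW$, where $W$ is the product of the factors other than that of $e$, and
\[
c=\frac{\lambda_r}{1+(\lambda_r-1)\pi_r(e)}.
\]
If $\lambda_r>1$, then $S_r\ge T/2$ and $\pi_r(e)\le2\ee^{-T/2}$. In all cases, therefore, $(1-\ell^{-9})\lambda_r\le c\le L$.

Put $\zeta=\ell^{-1/2}$, so that $(1+\zeta)\lambda_r^\zeta=1+o(1)$. By independence, Lemma~\ref{lem:moment} and \eqref{eq:budget},
\[
\E W=1,\qquad \E W^{1+\zeta}\le\exp\bigl(\zeta(1-\eps+o(1))\ell\bigr).
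\]
Since $\min\{1,u\}\ge u-u^{1+\zeta}$ for $u\ge0$, we obtain
\[
\E\min\{1,\theta cW\}
\ge\theta c\bigl(1-(\theta L)^\zeta\,\E W^{1+\zeta}\bigr)
\ge\theta c\bigl(1-\ee^{-(\eps-\delta-o(1))\sqrt\ell}\bigr).
\]
By Claim~\ref{clm:indep}(a), (b) and \ref{L4}, the event that prevents confirmation is independent of the pick and has probability at most $\ell^{-8}$. Hence $\P(C_v)\ge(1-2\ell^{-8})\lambda_r\theta$. Finally, Claim~\ref{clm:indep}(c) and \ref{L2} give
\[
\pi_{r+1}(e)=\pi_r(e)\prod_{v\in e\cap V_r}(1-\P(C_v))
\le\pi_r(e)\exp\bigl(-(1-3\ell^{-8})\lambda_rh\bigr).\qedhere
\]
\end{proof}

\subsection{The repair round}

The process may leave red edges open, and it may complete unguarded edges. Both are rare. By \eqref{eq:riemann}, \eqref{eq:open} and the last bound in \ref{L4}, for every red edge $e$ and active vertex $v$,
\begin{equation}\label{eq:rare}
\pi_{R+1}(e)\le2\ee^{-\ell^4},
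\qquad
\sum_{f:\,v\in K(f),\ |K(f)|>\ell^4}\theta^{|K(f)|-1}\le\ee^{-\ell^4}.
\end{equation}

Call an unguarded blue edge $f$ \emph{full} if all of $K(f)\setminus V_{R+1}$ is picked. This has probability at most $\theta^{|K(f)|-j(f)}$, by Claim~\ref{clm:indep}(b). A \emph{cause} at a final vertex $z$ is one of the following:
\begin{itemize}
\item a red edge $e\ni z$, which \emph{occurs} if $e$ is open at round $R+1$;
\item a red edge $e\ni z$ together with an unguarded blue edge $f$ that meets $e$ and has $j(f)=0$; this \emph{occurs} if $f$ is full.
\end{itemize}
By \ref{L3} and \eqref{eq:rare}, the probabilities of the causes at $z$ sum to at most $\beta:=\ee^{-\ell^3}$.

A \emph{threat} at a final vertex $u$ consists of an unguarded blue edge $f\ni u$ and a cause at each other final vertex of $f$. Its \emph{constituents} are these causes and the event that $f$ is full. It occurs if all its constituents occur.

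\begin{claim}\label{clm:repair}
There is a random choice of the coins for which every red edge always contains a safe final vertex at which no threat occurs. Under this choice, each vertex is picked with probability at most $(1+k^{-3})\theta$, and at each final vertex some cause occurs with probability at most $\theta$.
\end{claim}

\begin{proof}
Consider threats at distinct final vertices of a red edge $e$. We show that all their constituents are independent. Their dependency walks contain no final vertex. If constituents of the threats at two vertices $u\ne u'$ read a common coin, we get a closed walk using the incidence $(u,e)$ once. If two constituents of a single threat with edge $f$ do so, then one of them is a cause at some vertex $z$, and we get a closed walk using $(z,f)$ once. Both contradict $(*)$.

In particular, the probabilities of the threats at $u$ sum to at most
\begin{equation}\label{eq:threat}
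\sum_{\text{unguarded }f\ni u}\theta^{|K(f)|-j(f)}\beta^{j(f)-1}
\le\ee^{-\ell^4}+\frac\beta\theta\,\ee^{O(\ell^2)}\le k^{-2}.
\end{equation}
Here the edges with $j(f)=1$ are bounded by \eqref{eq:rare}, and the others by \ref{L4}.

Let $t=\lceil k^\delta\rceil$. For each red edge $e$, forbid
\begin{enumerate}[label=(\Alph*)]
\item the event that $e$ has fewer than $t$ safe final vertices;
\item for each choice of threats at $t$ distinct final vertices of $e$, the event that they all occur.
\end{enumerate}
If none of these events holds, then $e$ contains the required vertex.

We write $Q$ for any quantity bounded by $\exp(\ell^{O(1)})$. By \ref{L3} and \ref{L4}, each active vertex lies in at most $Q$ red or guarded edges. So the dependency walks from one vertex reach at most $Q$ coins, and each coin is reached from at most $Q$ vertices. In particular, all supports have size at most $Q$.

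By \ref{L2} and \eqref{eq:safe}, the expected number of safe final vertices in $e$ is at least $k^{\eps-\delta-o(1)}\ge k^{2\delta}$. By Claim~\ref{clm:indep}(d) and Chernoff's inequality, an event of type (A) has probability at most $\ee^{-t}$. These events put a load of at most $Q\ee^{-t}$ on each coin.

For type (B), fix an active vertex $w$. We bound the total probability of the threats, at all final vertices, that have $w$ in one of their edges. Those whose own edge $f$ contains $w$ have total probability at most $Q$, by \ref{L4} and $\beta\le\theta$. The causes with an edge containing $w$ have total probability at most $Q$, by \ref{L3} and \eqref{eq:rare}. The extensions of a given cause at $z$ to a threat contribute a factor of at most
\[
k\sum_{\text{unguarded }f\ni z}\theta^{|K(f)|-j(f)}\beta^{j(f)-2}\le Q,
\]
by \eqref{eq:threat}. So the total is at most $Q$. Given one such threat, there are at most $Q$ choices for $e$. By \eqref{eq:threat} and independence, the other $t-1$ threats contribute a factor of at most $(k\cdot k^{-2})^{t-1}$. Thus the events of type (B) also put a load of at most $Q\ee^{-t}$ on each coin.

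Lemma~\ref{lem:lll} now applies with $s=Q$ and $\omega=Q\ee^{-t}$. A pick or a cause is determined by at most $Q$ coins, so its probability grows by a factor of at most $1+k^{-3}$. Since $2\beta\le\theta$, the last assertion follows.
\end{proof}

Choose the coins as in Claim~\ref{clm:repair}, and give color $0$ to the following vertices.
\begin{enumerate}[label=(R\arabic*)]
\item Every confirmed vertex that lies in no full unguarded edge $f$ with $j(f)=0$.
\item For each red edge containing no vertex from (R1), one safe final vertex of that edge at which no threat occurs.
\end{enumerate}
The red edge in (R2) is open or meets a full unguarded edge with no final vertex. So a cause occurs at every vertex recolored in (R2). Let $I_0,\dots,I_m$ be the resulting color classes.

Every red edge contains a recolored vertex, so $I_1,\dots,I_m$ are independent in $G$. Suppose that an edge $f$ of $G'$ lies in $I_0$. Then $f$ is blue and its whole kernel has been recolored.

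If $f$ is guarded, let $v$ be a vertex of $K(f)$ in the latest round. All of $K(f)\setminus\{v\}$ is picked. If $f\in\B^<(v)$, then $v$ is not safe. If $f\in\B^=(v)$, then $v$ is neither final nor confirmed. In both cases $v$ was not recolored, a contradiction.

If $f$ is unguarded, then it is full. When $j(f)=0$, this contradicts (R1). When $j(f)\ge1$, causes occur at all final vertices of $f$. Hence a threat occurs at each of them, which contradicts (R2).

Inactive vertices keep their colors, so no part contains a member of $\M$, by \ref{L2}. This proves (1).

Given the labeling, each active vertex is recolored with probability at most $(1+k^{-3})\theta$. By the last assertion of Claim~\ref{clm:label}, for $i\ge1$,
\[
\P(v\in I_i)\ge x_0-k^{-3}-(1+k^{-3})^2x_0(R+1)p\theta
=x\bigl(1+h/k-O(\ell^4/k^2)\bigr)\ge x.
\]
This proves (2).

Finally, let $k$ be fixed. Then all degrees and supports are bounded, and the probabilities in $W_v$ are computed from neighborhoods of bounded size. By Lemma~\ref{lem:lll}, both resampling processes take $O_k(|V|)$ steps in expectation. This completes the proof of Theorem~\ref{thm:main}. \qed

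\section{Proofs of Theorems~\ref{thm:color} and~\ref{thm:frac}}\label{sec:deduce}

\begin{proof}[Proof of Theorem~\ref{thm:color}]
Put $m=\kappa=q-1$. By Lemma~\ref{lem:adm}, the pairs $(2,3/4)$ and $((1-1/q)c_*,1/q)$ are $\kappa$-admissible. One of them, say $(A,\alpha)$, satisfies $A^{1-1/q}\alpha^{1/q}=c_q$. Define $x,y>0$ by
\[
(q-1)x+y=1,\qquad (x/y)^{k-1}=A/\alpha.
\]
Then $mx/y=\kappa+O(1/k)$. By the AM--GM inequality, $x^{q-1}y\le q^{-q}$. Hence
\[
x^{k-1}\le q^{1-k}(A/\alpha)^{1/q}=\frac{A}{c_q\,q^{k-1}},
\qquad
y^{k-1}\le\frac{\alpha}{c_q\,q^{k-1}}.
\]
Theorem~\ref{thm:main}, applied with $G'=G$, gives the coloring. It also ensures that no member of a prescribed family $\M$ of disjoint $(k-1)$-sets is monochromatic.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:frac}]
Apply Theorem~\ref{thm:main} with $m=1$, $x=1/q$, $\kappa=1/(q-1)$, $(A,\alpha)=(c_*,0)$ and $G'$ edgeless. The set $I_1$ is independent and contains each vertex with probability at least $1/q$.
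\end{proof}

\section{Proofs of corollaries}\label{sec:cor}

\begin{proof}[Proof of Corollary~\ref{cor:random}]
Let $G=H_k(n,d)$, $\Delta=(1-\eps/2)c_q\,q^{k-1}\log k$ and $\gamma=\ee^{-k^2}$. The expected number of sets of $j$ edges that span at most $(k-1.1)j$ vertices is at most
\[
\Bigl(\frac{\ee dn}{kj}\Bigr)^j\ee^{kj}\Bigl(\frac{kj}n\Bigr)^{1.1j}
=\Bigl(\ee^{k+1}d\,(kj/n)^{0.1}\Bigr)^j.
\]
For large $k$, the sum over $1\le j\le\gamma n$ tends to zero as $n\to\infty$. So with high probability,
\begin{equation}\label{eq:sparse}
\text{any $j$ edges with $1\le j\le\gamma n$ span more than $(k-1.1)j$ vertices.}
\end{equation}

Let $B_0$ consist of the vertices of degree greater than $\Delta$, together with the vertices of all edges that meet another edge in at least two vertices. The empirical degree distribution converges to the Poisson distribution with mean $d$, and the expected number of such edges is bounded. Since $\Delta$ is exponential in $k$, we have $|B_0|\le\ee^{-k^3}n$ with high probability.

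Start with $B=B_0$ and enlarge it by the following rules, always preferring the first.
\begin{itemize}
\item If an edge has at least two vertices in $B$ and is not contained in $B$, add its vertices.
\item If two edges meet $B$ and share a vertex outside $B$, add the vertices of both.
\end{itemize}
After $j$ edges have been added, $|B|\le|B_0|+(k-1.5)j$. By \eqref{eq:sparse}, the procedure stops with $j\le2.5|B_0|$ and $|B|\le3k|B_0|$.

By \eqref{eq:sparse} again, $G[B]$ has fewer than $\gamma n$ edges, and every nonempty set of them has a vertex of degree one. So $G[B]$ can be $2$-colored greedily. Each edge meeting both $B$ and its complement has exactly $k-1$ vertices outside $B$, and these $(k-1)$-sets form a pairwise disjoint family $\M$. The hypergraph $G-B$ is linear and has maximum degree at most $\Delta$. Color it as in the proof of Theorem~\ref{thm:color}, with no member of $\M$ monochromatic. The two colorings together form a $q$-coloring of $G$. By Markov's inequality, the running time is polynomial with high probability.
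\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:edges}]
We use the trimming argument of~\cite{EL}. Fix $\eps>0$, and put $D=\lfloor(1-\eps)c_q\,q^{k-2}\log(k-1)\rfloor$. Let $G$ be linear, $k$-uniform and not $q$-colorable. Remove from each edge a vertex of largest degree in $G$. The resulting $(k-1)$-uniform hypergraph is linear and not $q$-colorable. By Theorem~\ref{thm:color}, it has a vertex $v$ of degree greater than $D$.

The vertices removed from the edges through $v$ are distinct by linearity, and each has degree greater than $D$ in $G$. The $i$th of them lies in at least $D+1-i$ edges that contain none of the previous ones. Hence $G$ has at least $D^2/2$ edges. Letting $\eps\to0$ completes the proof.
\end{proof}

\end{document}
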